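\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}

\title{Hypergraphs of girth 5 and points on a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we give a short proof that there are $r$-uniform hypergraphs with $N$ vertices, $N^{3/2-o(1)}$ edges, and girth at least 5. Haymaker, Tait, and Timmons obtained this bound for $r\in\{4,5,6\}$ using a set of multipliers found by computer, quadratic reciprocity, and the distribution of primes in arithmetic progressions. The proof here needs none of these, and it works for every $r\geq 3$. Cycles of length 3 and 4 are excluded for one reason: a line meets a Euclidean sphere in at most two points.
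\end{abstract}

\section{Introduction}

Let $\mathcal{H}$ be an \emph{$r$-uniform hypergraph}, that is, a family of $r$-element subsets of a finite vertex set. For $k\geq 2$, distinct vertices $v_1,\dots,v_k$ and distinct edges $E_1,\dots,E_k$ form a \emph{Berge $k$-cycle} if $v_j,v_{j+1}\in E_j$ for all $j$ modulo $k$. When there is no such cycle with $k\in\{2,3,4\}$, we say that $\mathcal{H}$ has \emph{girth at least 5}. Write $\mathrm{ex}_r(N,\mathcal{C}_{<5})$ for the largest number of edges that such a hypergraph can have on $N$ vertices. This function is $O_r(N^{3/2})$ \cite{GL}, and lower bounds on it have applications in coding theory \cite{ST}.

In 2003, Lazebnik and Verstra\"ete \cite{LV} proved that $\mathrm{ex}_3(N,\mathcal{C}_{<5})\sim\frac16N^{3/2}$. Timmons and Verstra\"ete \cite{TV} later stated, without proof, that a method of Ruzsa \cite{Ruzsa} gives $N^{3/2-o(1)}$ edges in every uniformity. Ruzsa's method uses a parabola over $\mathbb{F}_p$ to turn an equation in four variables into one in three, which is then avoided with Behrend's construction \cite{Behrend}.

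In 2024, Haymaker, Tait, and Timmons \cite{HTT} found a gap in this plan. The three-variable equations involve square roots modulo $p$, and these need not be small integers, as Behrend's construction requires. They recovered the bound $N^{3/2}e^{-O(\sqrt{\log N})}$ for $r\in\{4,5,6\}$ \cite[Theorem 1.1 and its proof]{HTT} by arranging that each square root either is an integer or does not exist in $\mathbb{F}_p$. This takes six special integers found in a computer search by Davini, a table of thirty factorizations, quadratic reciprocity, and the prime number theorem in arithmetic progressions. For $r\geq7$ they obtained $\Omega_r(N^{10/7})$ from codes of Dumer.

\subsection{Our results}

We treat the square roots as the real numbers that they are. They belong to a fixed subring of $\mathbb{R}$, in which they are bounded, and Behrend's argument runs in that ring just as it does in $\mathbb{Z}$. This has two consequences.

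\begin{itemize}
\item The proof becomes simpler. The multipliers are $2,4,\dots,2^r$, any odd prime may be used, and all 4-cycles are handled by one computation. We use only Bertrand's postulate and basic algebra; in particular, no Behrend-type result is quoted.
\item The restriction $r\leq 6$ disappears, so the statement from \cite{TV} follows as well.
\end{itemize}

\begin{theorem}\label{thm:main}
For every $r\geq3$ there is a constant $C_r$ such that, for all sufficiently large $N$,
\[
\mathrm{ex}_r(N,\mathcal{C}_{<5})\geq N^{3/2}e^{-C_r\sqrt{\log N}}.
\]
\end{theorem}

The ingredients have the following sources. The hypergraph is that of Ruzsa and Szemer\'edi \cite{RS}, with a Sidon set of multipliers as in \cite{LV,HTT}. The parabola and Lemma \ref{lem:identity} come from the proof of \cite[Theorem 7.3]{Ruzsa}, and the sphere is Behrend's. Yekhanin and Dumer \cite{YD} used, for BCH codes, the principle that a short linear dependence on a moment curve forces its parameters onto a line over a subfield. The closest work to Section \ref{sec:tools} is a recent paper of Yekhanin on nonlinear codes \cite[Section 4]{Yekhanin}. It already uses a sphere over a number field with a real embedding, reduction modulo a prime, and the determinant of a multiplication map. We claim no priority for that device. Our contribution is the short proof of Theorem \ref{thm:main} that results from combining these ideas.

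Section \ref{sec:setup} translates short cycles into equations. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Section \ref{sec:conclusion} notes what the proof leaves open.

\section{Ruzsa-Szemer\'edi Hypergraphs}\label{sec:setup}

Fix $r\geq3$. All constants below, including those implied by $O(\cdot)$ and $\Omega(\cdot)$, depend only on $r$.

\begin{definition}
Let $G$ be an abelian group of odd order and let $A\subseteq G$. The hypergraph $\mathcal{H}(A)$ has vertex set $G\times\{1,\dots,r\}$ and edges
\[
e(w,a)=\{(w+2^ia,\,i):1\leq i\leq r\},\qquad w\in G,\ a\in A.
\]
\end{definition}

The first two vertices of $e(w,a)$ determine $2a$, and hence $a$ and $w$. Thus $\mathcal{H}(A)$ has $r|G|$ vertices and $|G||A|$ edges.

\subsection{Berge cycles and their equations}

The next proposition is standard; compare \cite[Section 2]{HTT}.

\begin{proposition}\label{prop:cycle}
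If $\mathcal{H}(A)$ has a Berge $k$-cycle, then there are $a_1,\dots,a_k\in A$, with $a_j\neq a_{j+1}$ for all $j$ modulo $k$, and integers $c_1,\dots,c_k$, with $0<|c_j|<2^r$, such that
\[
\sum_{j=1}^k c_j=0\qquad\text{and}\qquad\sum_{j=1}^k c_ja_j=0.
\]
When $k=4$, we also have $c_1+c_3\neq0$.
\end{proposition}

\begin{proof}
Let the cycle have vertices $v_j=(g_j,i_j)$ and edges $E_j=e(w_j,a_j)$, and put $c_j=2^{i_{j+1}}-2^{i_j}$. As $v_j$ and $v_{j+1}$ are distinct vertices of $E_j$, we have $i_j\neq i_{j+1}$ and $g_{j+1}-g_j=c_ja_j$. So $0<|c_j|<2^r$, and both sums telescope. If $a_j=a_{j+1}$, then the common vertex $v_{j+1}$ forces $w_j=w_{j+1}$, contrary to $E_j\neq E_{j+1}$.

For $k=4$ we have $c_1+c_3=(2^{i_2}+2^{i_4})-(2^{i_1}+2^{i_3})$. This is nonzero, because the binary expansion of $2^i+2^j$ determines $\{i,j\}$, while $i_1\notin\{i_2,i_4\}$.
\end{proof}

\subsection{An identity for 4-cycles}

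We will apply the following computation of Ruzsa twice, once in a finite field and once in Euclidean space.

\begin{lemma}\label{lem:identity}
Let $c_1,\dots,c_4$ be integers. Let $X_1,\dots,X_4$ be elements of a field, or vectors in $\mathbb{R}^n$, in which case $X^2$ means $\|X\|^2$. If $\sum c_j=0$, $\sum c_jX_j=0$, and $\sum c_jX_j^2=0$, then
\[
c_1c_3(X_1-X_3)^2=c_2c_4(X_2-X_4)^2.
\]
\end{lemma}

\begin{proof}
Expanding shows that
\[
c_1c_3(X_1-X_3)^2=(c_1+c_3)(c_1X_1^2+c_3X_3^2)-(c_1X_1+c_3X_3)^2.
\]
By hypothesis, replacing the indices $1,3$ by $2,4$ negates each of the three brackets on the right. The right side is therefore unchanged.
\end{proof}

\section{Girth 5 in every uniformity}\label{sec:main}

\subsection{Tools from Number Theory}\label{sec:tools}

Let
\[
\Lambda=\{\pm\sqrt m: m=0,1,\dots,4^r\}\qquad\text{and}\qquad R=\mathbb{Z}[\Lambda]\subset\mathbb{R}.
\]
Note that $\Lambda$ contains every integer of absolute value at most $2^r$. The additive group of $R$ is torsion-free, and it is generated by the finitely many products of distinct elements of $\Lambda$. So it has a finite $\mathbb{Z}$-basis. Fix one, let $D$ be its size, and define the \emph{height} $h(z)$ of $z\in R$ to be the largest absolute value of a coordinate of $z$. Then
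\[
h(y+z)\leq h(y)+h(z)\qquad\text{and}\qquad h(yz)=O(h(y)h(z)).
\]

Let $p$ be an odd prime. The ideal $pR$ has index $p^D$, so it lies in a maximal ideal $P$, and $R/P=\mathbb{F}_q$ for a power $q$ of $p$ with $p\leq q\leq p^D$. Given $n\geq1$, identify $\mathbb{F}_q^n$ with the field $F=\mathbb{F}_{q^n}$ as a vector space over $\mathbb{F}_q$. Reducing each coordinate modulo $P$ gives an additive map
\[
R^n\to F,\qquad x\mapsto\overline{x}.
\]
It satisfies $\overline{\alpha x}=\overline{\alpha}\,\overline{x}$ for $\alpha\in R$, where $\overline\alpha\in\mathbb{F}_q$ is the residue of $\alpha$.

\begin{lemma}\label{lem:sphere}
There is a constant $K\geq1$ such that, for all $p$, $P$, and $n$ as above, some set $B\subset R^n$ with $|B|\geq K^{-n}q^{n-2}$ has the following properties.
\begin{enumerate}[(a)]
\item All vectors in $B$ have the same Euclidean length. In particular, no three distinct points of $B$ are collinear in $\mathbb{R}^n$.
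\item Let $k\leq4$, $x_1,\dots,x_k\in B$, and $\alpha_1,\dots,\alpha_k\in\Lambda$. If $\sum\overline{\alpha}_j\overline{x}_j=0$ in $F$, then $\sum\alpha_jx_j=0$ in $\mathbb{R}^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in P$ be nonzero. Multiplication by $z$ on $R$ is given by a nonsingular $D\times D$ integer matrix $M_z$ with entries $O(h(z))$. Since $zR\subseteq P$,
\[
q=[R:P]\leq[R:zR]=|\det M_z|=O(h(z)^D).
\]
Hence every nonzero element of $P$ has height $\Omega(q^{1/D})$.

Let $T=\{z\in R:h(z)\leq\delta q^{1/D}\}$, where $0<\delta\leq1$. If $k\leq 4$, $x_j\in T^n$, and $\alpha_j\in\Lambda$, then each coordinate of $\sum_{j=1}^k\alpha_jx_j$ has height $O(\delta q^{1/D})$. For a small enough constant $\delta$, such a coordinate lies in $P$ only if it is zero. So every subset of $T^n$ satisfies (b).

We have $|T|=(2\lfloor\delta q^{1/D}\rfloor+1)^D\geq\delta^Dq$. For $x\in T^n$, the number $\|x\|^2$ is an element of $R$ of height $O(nq^{2/D})$, so it takes $O(n^Dq^2)$ values. Let $B$ consist of the vectors that give the most frequent value. Then (a) holds, and $|B|=\Omega(\delta^{Dn}n^{-D}q^{n-2})$. This is at least $K^{-n}q^{n-2}$ for a large enough constant $K$.
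\end{proof}

\subsection{Ruzsa-Szemer\'edi Hypergraphs from Spheres}

Take $B$ from Lemma \ref{lem:sphere}, and let
\[
G=F\times F,\qquad A=\{(\overline{x},\overline{x}^2):x\in B\}.
\]
Property (b) with coefficients $1,-1$ shows that $x\mapsto\overline x$ is injective on $B$. Therefore $\mathcal{H}(A)$ has $rq^{2n}$ vertices and $q^{2n}|B|\geq K^{-n}q^{3n-2}$ edges.

\subsection{Proof of girth}\label{sec:girth}

Suppose that $\mathcal{H}(A)$ has a Berge $k$-cycle with $2\leq k\leq4$. Take $c_j$ and $a_j=(\overline{x}_j,\overline{x}_j^2)$ from Proposition \ref{prop:cycle}, where $x_j\in B$. Then $x_j\neq x_{j+1}$ for all $j$, and
\begin{equation}\label{eq:finite}
\sum c_j\overline{x}_j=0,\qquad\sum c_j\overline{x}_j^2=0.
\end{equation}
The same two equations hold over the reals:
\begin{equation}\label{eq:real}
\sum c_jx_j=0,\qquad\sum c_j\|x_j\|^2=0.
\end{equation}
Here the first follows from (b), and the second from (a) and $\sum c_j=0$.

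\medskip\noindent{\em No $2$-cycles:} By \eqref{eq:real}, $c_1(x_1-x_2)=0$. This contradicts $x_1\neq x_2$.

\medskip\noindent{\em No $3$-cycles:} By \eqref{eq:real}, $c_1(x_1-x_3)+c_2(x_2-x_3)=0$. So the distinct points $x_1,x_2,x_3$ are collinear, which contradicts (a).

\medskip\noindent{\em No $4$-cycles:} Recall that $c_1+c_3\neq0$, and write the linear equation in \eqref{eq:real} as
\begin{equation}\label{eq:line}
(c_1+c_3)(x_2-x_3)=c_1(x_1-x_3)-c_4(x_2-x_4).
\end{equation}
Lemma \ref{lem:identity} applied to \eqref{eq:real} gives
\[
c_1c_3\|x_1-x_3\|^2=c_2c_4\|x_2-x_4\|^2.
\]
If both sides were zero, then \eqref{eq:line} would give $x_2=x_3$. Hence $x_1\neq x_3$, and $c_1c_3$ and $c_2c_4$ have the same sign. Put $\alpha=\sqrt{|c_1c_3|}$ and $\beta=\sqrt{|c_2c_4|}$, which are nonzero elements of $\Lambda$. Lemma \ref{lem:identity} applied to \eqref{eq:finite} now gives
\[
\overline{\alpha}^2(\overline{x}_1-\overline{x}_3)^2=\overline{\beta}^2(\overline{x}_2-\overline{x}_4)^2.
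\]
As $F$ is a field, $\overline{\alpha}(\overline{x}_1-\overline{x}_3)=\pm\overline{\beta}(\overline{x}_2-\overline{x}_4)$, and then (b) yields
\[
\alpha(x_1-x_3)=\pm\beta(x_2-x_4).
\]
So $x_2-x_4$ is a real multiple of $x_1-x_3$. By \eqref{eq:line}, the same is true of $x_2-x_3$. Once again the distinct points $x_1,x_2,x_3$ are collinear, which contradicts (a).

\subsection{Proof of Theorem \ref{thm:main}}

Let $N$ be large and put $L=\sqrt{\log N}$. By Bertrand's postulate there is an odd prime $p$ with $e^L\leq p\leq2e^L$. Choose $P$ as in Section \ref{sec:tools}, so that $e^L\leq q\leq(2e^L)^D$. Let $n$ be the largest integer with $rq^{2n}\leq N$. Then $1\leq n\leq L$ and $q^{n+1}>(N/r)^{1/2}$.

The hypergraph $\mathcal{H}(A)$ has at most $N$ vertices, and its girth is at least 5 by Section \ref{sec:girth}. Its number of edges is at least
\[
K^{-n}q^{3n-2}\geq K^{-L}q^{-5}(N/r)^{3/2}\geq N^{3/2}e^{-O(L)}.
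\]
Adding isolated vertices completes the proof.\hfill\rule{0.5em}{0.5em}

\section{Conclusion}\label{sec:conclusion}

Haymaker, Tait, and Timmons proposed reaching all uniformities by finding, for arbitrary $a,b\in\mathbb{F}_p$, a set of size $p^{1-o(1)}$ with only trivial solutions to $aX+bY=(a+b)Z$ \cite[Question 6.1]{HTT}. The proof above bypasses that question and does not answer it. It relies on the coefficients being reductions of finitely many fixed \emph{real} algebraic integers. The same argument fails over $\mathbb{C}$, where the quadric $\sum z_i^2=1$ contains lines once $n\geq3$.

We have made no attempt to keep $D$, and hence $C_r$, small. We also do not know whether the factor $e^{-C_r\sqrt{\log N}}$ in Theorem \ref{thm:main} can be replaced by a constant for any $r\geq4$.

\end{document}
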